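\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\hxc}{hxc}
\DeclareMathOperator{\sxc}{sxc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title{Almost all $0/1$-polytopes have polynomial-size lifts\\ over hyperbolicity cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Counting arguments show that almost all $0/1$-polytopes in $\R^d$ have exponential linear and semidefinite extension complexity. These arguments have been carried over to convex cones whose factorizations can be normalized. Hyperbolicity cones are the natural next class, and normalization is known to fail for some of them. We show that for this class the lower bound itself is false: almost every $0/1$-polytope in $\R^d$ is a projection of an affine section of a hyperbolicity cone whose dimension and degree are polynomial in $d$. Thus hyperbolic lifts of $0/1$-polytopes are typically exponentially smaller than semidefinite lifts. The polynomial bound holds whenever each valid inequality cuts off only polynomially many vertices of the cube, and it holds for the base polytope of every sparse paving matroid. We obtain a similar separation for polygons inscribed in a parabola.
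\end{abstract}

\section{Introduction}

A homogeneous real polynomial $h$ on $\R^n$ is \emph{hyperbolic} with respect to $e\in\R^n$ if $h(e)\neq0$ and, for every $y\in\R^n$, the polynomial $t\mapsto h(y+te)$ has only real roots. Its \emph{hyperbolicity cone}
\[
\mathcal C(h):=\{y\in\R^n\,:\,h(y+te)\neq 0\quad\text{for all}\quad t>0\}
\]
is closed and convex~\cite{Garding}, and $-\log|h|$ is a self-concordant barrier for it~\cite{Guler}. Nonnegative orthants, positive semidefinite cones and all other homogeneous cones arise in this way. A \emph{lift} of a convex set $P$ over a cone $\mathcal C$ is a representation $P=\pi(\mathcal C\cap L)$, where $L$ is an affine subspace and $\pi$ is an affine map. Lifts of a polytope are governed by factorizations of its slack matrix over the cone and its dual~\cite{Yannakakis,GPT}.

Rothvoss~\cite{Rothvoss} proved by counting that some $0/1$-polytopes have only exponentially large lifts over orthants. Fiorini, Rothvoss and Tiwary~\cite{FRT} applied the method to polygons. Bri\"et, Dadush and Pokutta~\cite{BDP} extended it to positive semidefinite cones, and Averkov, Kaibel and Weltge~\cite{AKW} gave a geometric proof. Brown, Pashkovich and Tun\c{c}el~\cite{BPT} showed that the method applies to any cone whose factorizations can be normalized with a moderate constant. They established normalization for homogeneous cones and found a hyperbolicity cone for which it is impossible. This leaves open whether the lower bound holds for hyperbolicity cones by some other argument. Lower bounds for lifts over these cones were also asked for by Saunderson~\cite{Saunderson}.

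In the opposite direction, Raghavendra, Ryder, Srivastava and Weitz~\cite{RRSW} asked whether hyperbolicity cones can do more for combinatorial optimization than semidefinite cones. They perturbed elementary symmetric polynomials to obtain cones whose descriptions as spectrahedra are exponentially large. Earlier, Amini and Br\"and\'en~\cite{AB} had encoded every uniform hypergraph in a hyperbolic polynomial. Recently, hyperbolicity cones with no semidefinite lift at all were constructed in~\cite{OpenAIlax}. None of these results gives a small lift of a polytope. To our knowledge, no superpolynomial gap between hyperbolic and semidefinite lifts of polytopes was known. We show that the gap is exponential for almost all $0/1$-polytopes.

\subsection{Problem of Lifting over Hyperbolicity Cones}

The \emph{size} of a hyperbolicity cone $\mathcal C(h)\subseteq\R^n$, and of a lift over it, is $\max\{n,\deg h\}$. The \emph{hyperbolic extension complexity} $\hxc(P)$ is the least size of such a lift of $P$. We write $\sxc(P)$ for the least order of a positive semidefinite cone over which $P$ has a lift. The problem is to determine how large $\hxc(\conv X)$ is for a typical set $X\subseteq\{0,1\}^d$.

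\begin{thm}\label{thm:main}
There is an absolute constant $c$ such that for every $d\geq2$, all but a $2^{-d}$ fraction of the sets $X\subseteq\{0,1\}^d$ satisfy
\[
\hxc(\conv X)\leq d^{c}\,.
\]
\end{thm}

In contrast, for $d\geq3$, all but a $2^{-2^{d-1}}$ fraction of these sets satisfy $\sxc(\conv X)>2^{d/4}/(3\sqrt d)$, see~\cite{AKW}. Theorem~\ref{thm:main} follows from a statement that holds for every $X$.

\begin{thm}\label{thm:relaxation}
There is an absolute constant $c$ with the following property. For all positive integers $d,m$ and every $X\subseteq\{0,1\}^d$, there is a convex set $Z$ such that
\begin{enumerate}[(i)]
\item $\conv X\subseteq Z\subseteq[0,1]^d$ and $\hxc(Z)\leq(d+m)^c$;
\item $Z$ satisfies every linear inequality that is valid for $X$ and is violated by at most $m$ points of $\{0,1\}^d$.
\end{enumerate}
\end{thm}

Linear relaxations in a similar spirit were given by Fiorini, Huynh and Weltge~\cite{FHW}. Their size depends on the size of a Boolean formula for $X$, whereas Theorem~\ref{thm:relaxation} assumes nothing about $X$.

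These results concern dimension and degree. Our polynomials are not given by short formulas, and we do not obtain an efficient algorithm. The exponent $c$ is very large, and we make no attempt to reduce it. We also make no claim about the cut or matching polytopes, for which a valid inequality can cut off exponentially many vertices of the cube. Their semidefinite extension complexity is studied in~\cite{LRS,OpenAImatching}.

In Section~\ref{sec:approx}, we develop two tools for passing from analytic functions to hyperbolic polynomials. In Section~\ref{sec:separation}, we construct a small hyperbolicity cone that separates an arbitrary set of codewords from the remaining ones by a constant margin. In Section~\ref{sec:extension}, we turn this separation into exact lifts and compare the outcome with the counting bounds.

\section{Hyperbolicity and Approximation}\label{sec:approx}

Approximating a polynomial usually destroys its hyperbolicity. In this section, we first show that the damage can be repaired as long as the roots stay close to the real line. Smoothing a hyperbolic polynomial with a differential operator goes back to Nuij~\cite{Nuij}. We use the backward heat flow, whose effect on nonreal roots was determined by de Bruijn~\cite{deBruijn}. For a nonconstant univariate polynomial $f$, let $\rho(f)$ be the largest real part of a root of $f$.

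\begin{lemma}\label{lem:smoothing}
Let $F$ be a real polynomial of degree $D\geq1$ on $\R^n$ whose homogeneous part of degree $D$ does not vanish at $e$. Put $F_y(t):=F(y+te)$. Suppose that $\eta>0$ and that, for every $y\in\R^n$, all roots of $F_y$ satisfy $|\im t|\leq\eta$. Then there is a polynomial $h$ of degree $D$ on $\R\times\R^n$, hyperbolic with respect to $(0,e)$, such that for all $y\in\R^n$
\[
\rho(F_y)\leq-2\eta\sqrt D\quad\Longrightarrow\quad(1,y)\in\mathcal C(h)\quad\Longrightarrow\quad\rho(F_y)\leq0\,.
\]
\end{lemma}

\begin{proof}
Let $G:=\exp(-\eta^2\partial_e^2/2)F$, where $\partial_e$ is the derivative in direction $e$. The polynomials $F$ and $G$ have the same homogeneous part of degree $D$, and $G_y=\exp(-\eta^2\partial_t^2/2)F_y$.

We recall de Bruijn's argument that $G_y$ has only real roots. Let $f$ be a nonconstant real polynomial whose roots satisfy $(\im t)^2\leq\Delta$. Let $\varepsilon>0$, and suppose that $\im t>0$ and $(\im t)^2>\Delta-\varepsilon^2$. Each real linear factor of $f$ has larger modulus at $t+\ii\varepsilon$ than at $t-\ii\varepsilon$. So does each factor $(t-a)^2+b^2$ with $a,b$ real, because the difference of the squared moduli is
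\[
8\varepsilon\,(\im t)\left(|t-a|^2+\varepsilon^2-b^2\right)>0\,.
\]
Hence the roots of $\cos(\varepsilon\partial_t)f=\frac12(f(t+\ii\varepsilon)+f(t-\ii\varepsilon))$ satisfy $(\im t)^2\leq\max\{\Delta-\varepsilon^2,0\}$. It follows that $\cos(\eta\partial_t/\sqrt\ell)^\ell F_y$ has only real roots for every integer $\ell\geq1$. These polynomials converge to $G_y$ as $\ell\to\infty$, so $G_y$ has only real roots.

Next we compare $\rho(F_y)$ and $\rho(G_y)$. The Grace--Walsh--Szeg\H{o} theorem~\cite[Section 3.4]{RS} says that a symmetric multiaffine function that vanishes at $(\alpha_1,\dots,\alpha_D)$, with all $\alpha_j$ in a closed half-plane, also vanishes at $(\alpha,\dots,\alpha)$ for some $\alpha$ in that half-plane. Let $\mathcal T$ be one of the operators $\exp(\mp\eta^2\partial_t^2/2)$, let $f$ have degree $D$, and let $t_0$ be a root of $\mathcal Tf$. Apply the theorem to the value of $\mathcal T\prod_j(t-\alpha_j)$ at $t_0$. We get $\alpha$ with $\re\alpha\leq\rho(f)$ such that $t_0-\alpha$ is a root of $\mathcal T t^D$. Thus $\rho(\mathcal Tf)\leq\rho(f)+\rho(\mathcal Tt^D)$.

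The roots of the Hermite polynomial $\exp(-\partial_t^2/2)t^D$ lie in $[-2\sqrt D,2\sqrt D]$. The roots of $\mathcal Tt^D$ are these numbers multiplied by $\eta$ for the sign $-$, and by $\ii\eta$ for the sign $+$. Using the first operator on $F_y$ and the second on $G_y$, we obtain
\begin{equation}\label{eq:shift}
\rho(F_y)\leq\rho(G_y)\leq\rho(F_y)+2\eta\sqrt D\,.
\end{equation}

Finally, let $h(\lambda,y):=\lambda^DG(y/\lambda)$. The coefficient of $t^D$ in $h(\lambda,y+te)$ is a nonzero constant. All roots in $t$ are real if $\lambda\neq0$, and by continuity also if $\lambda=0$. So $h$ is hyperbolic with respect to $(0,e)$. We have $(1,y)\in\mathcal C(h)$ exactly when $\rho(G_y)\leq0$, and the lemma follows from~\eqref{eq:shift}.
\end{proof}

The second tool approximates analytic functions by rational functions whose denominator is a product of real linear factors. Let $\D$ be the open unit disc. For $x\in\C\setminus[-1,0]$, let $\zeta(x)$ be the unique solution in $\D$ of
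\[
\zeta+\zeta^{-1}=4x+2\,.
\]
The function $\zeta$ is holomorphic and commutes with complex conjugation. The Chebyshev polynomials $T_k$ satisfy $T_k(2x+1)=(\zeta^k+\zeta^{-k})/2$.

\begin{lemma}\label{lem:rational}
Let $f$ be a bounded holomorphic function on $\D^M$ that is real on $(-1,1)^M$. Let $0<\gamma\leq1/2$, let $K\geq1/\gamma$ be an integer, and put $Q(x):=\prod_{i=1}^MT_K(2x_i+1)$. There is a real polynomial $g$, of degree at most $K$ in each variable, such that
\[
\left|f(\zeta(x_1),\dots,\zeta(x_M))-\frac{g(x)}{Q(x)}\right|\leq\|f\|_\infty\,M\,(6/\gamma)^M\exp(-\gamma K)
\]
whenever every $x_i$ is at distance at least $\gamma$ from $[-1,0]$.
\end{lemma}

\begin{proof}
Let $x\in\C$ be at distance at least $\gamma$ from $[-1,0]$, and write $\zeta=\zeta(x)$. Then
\[
2\gamma\leq|2x+1-\cos(\arg\zeta)|\leq\frac{|\zeta|^{-1}-|\zeta|}{2}\leq\frac{1-|\zeta|}{|\zeta|}\,,
\]
so $|\zeta|\leq1-\gamma$. Put $r_k(x):=T_{K-k}(2x+1)/T_K(2x+1)$ for $0\leq k\leq K$, and $r_k:=0$ for $k>K$. For $k\leq K$ we have
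\[
|r_k(x)-\zeta^k|=\left|\frac{\zeta^{2K-k}-\zeta^{2K+k}}{1+\zeta^{2K}}\right|\leq4|\zeta|^{2K-k}\,.
\]
Therefore $\sum_{k\geq0}|r_k(x)-\zeta^k|\leq(5/\gamma)\exp(-\gamma K)$, and both $\sum_k|\zeta|^k$ and $\sum_k|r_k(x)|$ are at most $6/\gamma$.

The Taylor coefficients of $f$ are real and have modulus at most $\|f\|_\infty$. In the Taylor series, replace each power $\zeta_i^k$ by $r_k(x_i)$. The result has the form $g/Q$. Making the replacement one variable at a time gives the error bound.
\end{proof}

\section{Separation by Hyperbolicity Cones}\label{sec:separation}

We encode integers by their residues modulo small primes, as in the fingerprinting method of Karp and Rabin~\cite{KR}. Let $d$ and $q$ be positive integers. Let $\mathcal P$ be the set of primes not exceeding $q$, and let $R:=|\mathcal P|$. For $p\in\mathcal P$, let $I^p$ be the set of the $p$ residue classes modulo $p$. Put
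\[
I:=\bigcup_{p\in\mathcal P}I^p\,,\qquad M:=|I|\leq qR\leq q^2\,.
\]
For $k\in\{0,\dots,2^d-1\}$, let $I_k\subseteq I$ consist of the $R$ classes that contain $k$, and let $\chi_k\in\R^I$ be its indicator vector. A positive integer below $2^d$ has fewer than $d$ prime divisors, so
\begin{equation}\label{eq:overlap}
|I_k\cap I_{k'}|\leq d\qquad\text{for all}\quad k\neq k'\,.
\end{equation}
The points $\chi_k$ are vertices of the product of simplices
\[
W:=\Big\{w\in\R_+^I\,:\,\sum_{i\in I^p}w_i=1\quad\text{for all}\quad p\in\mathcal P\Big\}\,.
\]

\begin{thm}\label{thm:separation}
There are absolute constants $\delta\in(0,1/4]$ and $q_0\in\mathbb N$ with the following property. Let $q\geq\max\{q_0,d^{100}\}$, and let $S\subseteq\{0,\dots,2^d-1\}$ be arbitrary. Then there is a hyperbolic polynomial $h$ on $\R^{M+2}$ of degree at most $2q^{18}$, and a preimage $\mathcal K\subseteq\R\times\R^I$ of $\mathcal C(h)$ under a linear map, such that
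\begin{enumerate}[(i)]
\item $(1,\chi_k)\in\mathcal K$ for all $k\in\{0,\dots,2^d-1\}\setminus S$;
\item $(1,w)\notin\mathcal K$ whenever $w\in W$, $s\in S$, and $w_i\geq1-\delta$ for all $i\in I_s$.
\end{enumerate}
\end{thm}

Deciding independently about each member of a large family of nearly disjoint sets is also the idea behind the matroids of Balcan and Harvey~\cite{BH}. For hyperbolic polynomials, independent decisions were made in~\cite{AB,RRSW}, with margins that tend to zero. It is essential for us that $\delta$ is a constant.

Here is the plan of the proof. A product with one linear factor for each $s\in S$ would separate the points, but its degree would be exponential. We use factors $\Lambda-\psi_s$ instead, where $\Lambda$ and $\psi_s$ are analytic. Each factor has only real zeros along a fixed direction. In addition, at every complex point all but $q$ of the functions $\psi_s$ are exponentially small. The product of the factors $1-\psi_s/\Lambda$ can then be truncated after $O(q)$ terms, and Lemma~\ref{lem:rational} turns it into a polynomial. Both steps move the zeros only slightly, so Lemma~\ref{lem:smoothing} applies.

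For the rest of this section, $q\geq d^{100}$ and $q$ exceeds a sufficiently large absolute constant. In particular, $R\geq q^{0.995}$ by Chebyshev's bound. Constants in $O(\cdot)$ are absolute, and $o(1)$ tends to zero with $1/q$, uniformly in all other data. We fix
\[
\beta:=q^{-1/20}\,,\qquad\sigma:=q^{-3}\,,\qquad\eta:=q^{-10}\,,\qquad J:=6q\,,\qquad K:=q^{16}\,.
\]

\subsection{Analytic Factors}

For $\zeta\in\D$, let $u:=(1-\zeta)^2$ and $a:=(1-\zeta)^{1/2}$, with the principal branch. We write $u(x)$ and $a(x)$ for their values at $\zeta(x)$.

\begin{lemma}\label{lem:ua}
The functions $u$ and $a$ satisfy the following:
\begin{enumerate}[(a)]
\item $|u|<4$, $|a|<\sqrt2$, $|\arg a|<\pi/4$ and $|u|\leq4\re a$ on $\D$;
\item $|u(x)|\leq4|x|$ and $|a(x)|\leq(4|x|)^{1/4}$;
\item if $\im x>0$, then $\im u(x)>0$ and $\im a(x)>0$;
\item $u_1:=u(1)=12-8\sqrt2>2/3$, and $|u(x)-u_1|\leq8|x-1|$ for $|x-1|\leq1/2$.
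\end{enumerate}
\end{lemma}

\begin{proof}
We have $\re(1-\zeta)>0$, $|1-\zeta|<2$ and $u=a^4$. Together with $|a|\leq\sqrt2\re a$, this gives (a). The identity $u(x)=4x\zeta(x)$ gives (b). If $\im x>0$, then $\im\zeta(x)<0$, so $0<\arg(1-\zeta(x))<\pi/2$; this gives (c). Part (d) follows from $\zeta(1)=3-2\sqrt2$ and Cauchy's estimate for $u'$.
\end{proof}

Let $u_i$ and $a_i$ be the functions $u$ and $a$ of the coordinate of $\D^I$ indexed by the class $i\in I$. For $s\in\{0,\dots,2^d-1\}$, define
\[
U:=\frac1R\sum_{i\in I}u_i\,,\qquad A:=\frac1R\sum_{i\in I}a_i\,,\qquad U_s:=\frac1R\sum_{i\in I_s}u_i\,,\qquad A_s:=\frac1R\sum_{i\in I_s}a_i\,.
\]
With $C_0:=2^{53}$ and
\[
\Phi(z_1,z_2,z_3):=z_1^{17}\left(1-\big(1-\exp(-\beta/z_2)\big)^{16}\right)\exp(-\beta^{16}z_3)\,,
\]
we put
\[
\psi_s:=\Phi(U_s,A_s,A)\,,\qquad B:=C_0\,(U+\beta^{16}A)\,.
\]
All these functions are holomorphic on $\D^I$ and real on $(-1,1)^I$. We also regard them as functions of $x\in(\C\setminus[-1,0])^I$, through $\zeta_i=\zeta(x_i)$. Since $M/R\leq q$, we have $|B|\leq6C_0q\leq q^2$.

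On $W$, the function $\psi_s$ is close to $U_s^{17}$. The other two factors of $\Phi$ suppress it when $A_s$ is small or $A$ is large. The role of $B$ is to dominate the imaginary part of every $\psi_s$.

\begin{lemma}\label{lem:factors}
The functions $\psi_s$ and $B$ satisfy the following:
\begin{enumerate}[(a)]
\item $|\psi_s|\leq2^{16}|U_s|^{17}\exp\big(-\re(\beta/A_s)-\beta^{16}\re A\big)\leq2^{50}$ on $\D^I$;
\item if $\im x_i>0$ for all $i\in I$, then $\im B\geq|\im\psi_s|$;
\item at every point of $\D^I$, the set $S$ has a partition $S_1\cup S_2$ with $|S_1|\leq q$ and $\sum_{s\in S_2}|\psi_s|\leq\eta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ua}(a), the triple $(U_s,A_s,A)$ lies in the set
\[
\Omega:=\{z\in\C^3\,:\,|z_1|\leq4\,,\quad|z_1|\leq4\re z_2\,,\quad\re z_2>0\,,\quad\re z_3>0\}\,,
\]
which is convex and closed under conjugation. On $\Omega$, the number $E:=\exp(-\beta/z_2)$ satisfies
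\[
|E|\leq1\,,\qquad|1-E|\leq\beta/|z_2|\,,\qquad|1-(1-E)^{16}|\leq2^{16}|E|\,.
\]
This proves (a). It also gives the following bounds on $\Omega$:
\[
|\partial_1\Phi|\leq17\cdot4^{16}\cdot2^{16}\leq2^{53}\,,\qquad
|\partial_2\Phi|\leq16\,\beta^{16}\frac{|z_1|^{17}}{|z_2|^{17}}\leq2^{38}\beta^{16}\,,\qquad
|\partial_3\Phi|\leq2^{50}\beta^{16}\,.
\]

For (b), Lemma~\ref{lem:ua}(c) gives $0\leq\im U_s\leq\im U$ and $0\leq\im A_s\leq\im A$. The segment from $(\re U_s,\re A_s,\re A)$ to $(U_s,A_s,A)$ lies in $\Omega$, and $\Phi$ is real at its first endpoint. Integrating along it yields
\[
|\im\psi_s|\leq2^{53}\im U_s+2^{38}\beta^{16}\im A_s+2^{50}\beta^{16}\im A\leq\im B\,.
\]

For (c), let $\tau:=q^{0.02}$, let $S_1:=\{s\in S:|\psi_s|>2^{50}\exp(-\tau)\}$, and let $S_2:=S\setminus S_1$. Since $d\leq q^{0.01}$, the sum over $S_2$ is at most $2^{d+50}\exp(-\tau)\leq\eta^2$.

We bound $|S_1|$ by the double counting used for the Johnson bound in coding theory. Suppose that $S_1$ contains $\ell:=\lceil q^{0.9}\rceil$ distinct elements. By (a), we have $\re A<\tau\beta^{-16}=q^{0.82}$, and each of these elements satisfies $\re(1/A_s)<\tau/\beta=q^{0.07}$. Since $|\arg A_s|<\pi/4$, we have $\re A_s\cdot\re(1/A_s)>1/2$. Hence $\re A_s>q^{-0.07}/2$.

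If $i\in I$ lies in $n_i$ of the $\ell$ sets $I_s$, then $n_i\leq1+\binom{n_i}2$. Moreover, $\sum_i\binom{n_i}2\leq\binom\ell2d$ by~\eqref{eq:overlap}. Summing over the $\ell$ elements and using $0<\re a_i<\sqrt2$, we get
\[
\frac{q^{0.83}}2<\frac1R\sum_{i\in I}n_i\re a_i\leq\re A+\frac{\sqrt2\,d}{R}\binom\ell2\leq q^{0.82}+2q^{0.815}\,.
\]
This is false for large $q$. Thus $|S_1|<\ell\leq q$.
\end{proof}

\subsection{Polynomial Approximation of the Product}

Let $\theta$ be one more variable, and put
\[
\Lambda:=\theta+B\,,\qquad Q(x):=\prod_{i\in I}T_K(2x_i+1)\,,\qquad\Pi(z):=\prod_{s\in S}(1-z\psi_s)\,.
\]
We call $(\theta,x)\in\C\times\C^I$ \emph{safe} if every $x_i$ is at distance at least $\sigma\eta$ from $[-1,0]$, and
\[
|\Lambda|\geq\eta\qquad\text{and}\qquad|\Lambda-\psi_s|\geq\eta\qquad\text{for all}\quad s\in S\,.
\]

\begin{lemma}\label{lem:polynomial}
There is a real polynomial $F(\theta,x)$ of degree $D:=J+KM\leq2q^{18}$ whose homogeneous part of degree $D$ is a positive multiple of $\theta^J\prod_ix_i^K$, and which satisfies
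\[
\left|\frac{F}{Q\Lambda^J}-\Pi(1/\Lambda)\right|<|\Pi(1/\Lambda)|
\]
at every safe point. In particular, $F$ does not vanish at safe points.
\end{lemma}

\begin{proof}
Write $\Pi(z)=\sum_{j\geq0}b_jz^j$, where the $b_j$ are functions on $\D^I$ and $b_0=1$. For $|z|=\eta^{-2}$, parts (a) and (c) of Lemma~\ref{lem:factors} give
\[
|\Pi(z)|\leq(1+2^{50}\eta^{-2})^q\exp(1)\leq\eta^{-3q}\,.
\]
By Cauchy's estimate, $|b_j|\leq\eta^{2j-3q}$ on $\D^I$. Consider the truncation
\[
\Psi:=\sum_{j=0}^Jb_j\Lambda^{J-j}=\theta^J+\sum_{j=0}^{J-1}f_j\,\theta^j\,.
\]
The coefficients $f_j$ are holomorphic on $\D^I$ and real on $(-1,1)^I$, and
\[
|f_j|\leq2\eta^{-3q}(1+q^2)^J\leq\exp(q^2)\,.
\]
Apply Lemma~\ref{lem:rational} with $\gamma:=\sigma\eta=q^{-13}$, so that $\gamma K=q^3$. We obtain real polynomials $g_j$, of degree at most $K$ in each variable, such that at safe points
\[
|f_j-g_j/Q|\leq\exp(q^2)\,q^2\,(6q^{13})^{q^2}\exp(-q^3)\leq\exp(-q^2)\,.
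\]
Define
\[
F:=\theta^JQ+\sum_{j=0}^{J-1}g_j\,\theta^j\,.
\]
Its degree and its leading homogeneous part are as stated.

Now fix a safe point. Since $|\Lambda|\geq\eta$, the truncation error is
\[
\left|\Psi\Lambda^{-J}-\Pi(1/\Lambda)\right|\leq\sum_{j>J}\eta^{j-3q}\leq\eta^{3q}\,.
\]
Since $|\theta|\leq|\Lambda|+q^2$, we have $\max\{1,|\theta|\}\leq\eta^{-2}|\Lambda|$. So the approximation error is
\[
\left|F/Q-\Psi\right|\,|\Lambda|^{-J}\leq J\exp(-q^2)\,\eta^{-2J}\leq\eta^{3q}\,.
\]

It remains to show that $|\Pi(1/\Lambda)|>2\eta^{3q}$. Every factor $1-\psi_s/\Lambda$ has modulus at least $1/2$ if $|\Lambda|\geq2^{51}$, and at least $2^{-51}\eta$ otherwise. In both cases its modulus is at least $\eta^{3/2}$. We use this for the at most $q$ factors with $s\in S_1$. The product of the factors with $s\in S_2$ has modulus at least $1-\sum_{s\in S_2}|\psi_s|/\eta\geq1/2$. Hence $|\Pi(1/\Lambda)|\geq\eta^{3q/2}/2>2\eta^{3q}$.
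\end{proof}

\subsection{Construction of the Cone}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
Let $F$ be as in Lemma~\ref{lem:polynomial}, and let $e:=(1,\sigma\one)\in\R\times\R^I$. The leading homogeneous part of $F$ is positive at $e$. Put $\kappa:=u(1)^{17}$ and $\theta_0:=-C_0\,u(1)$. For $w\in W$, define
\[
\varphi_w(t):=F(\theta_0+t,\;w+\sigma t\one)\,.
\]

\emph{Claim 1:} For every real $y=(\theta,x)$, all roots of $t\mapsto F(y+te)$ satisfy $|\im t|\leq\eta$.

\emph{Proof of Claim 1:} By conjugation, it is enough to rule out $\im t>\eta$. For such $t$, every coordinate of $x+\sigma t\one$ has imaginary part larger than $\sigma\eta$. By Lemma~\ref{lem:factors}(b), both $\im\Lambda$ and $\im(\Lambda-\psi_s)$ are at least $\im t$ at the point $y+te$. So this point is safe. \hfill$\Diamond$

\emph{Claim 2:} If $k\in\{0,\dots,2^d-1\}\setminus S$, then $\rho(\varphi_{\chi_k})\leq\kappa/4$.

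\emph{Proof of Claim 2:} Suppose that $t$ is a root with $\re t>\kappa/4$, and let $x:=\chi_k+\sigma t\one$. Then $\re x_i\geq\sigma\eta$ for all $i$. The point $(\theta_0+t,x)$ is not safe, so
\begin{equation}\label{eq:unsafe}
|\Lambda|<\eta\qquad\text{or}\qquad|\Lambda-\psi_s|<\eta\quad\text{for some}\quad s\in S\,.
\end{equation}
Thus $|\Lambda|\leq2^{50}+1$. As $\Lambda=\theta_0+t+B$ and $B=O(q)$, we get $t=O(q)$ and $\sigma t=O(q^{-2})$.

By Lemma~\ref{lem:ua}, we have $u(x_i)=u(1)+O(q^{-2})$ for $i\in I_k$. For $i\notin I_k$, we have $u(x_i)=O(q^{-2})$ and $a(x_i)=O(q^{-1/2})$. Since $M/R\leq q$, it follows that $U=u(1)+o(1)$ and $\beta^{16}A=O(q^{-0.3})$. Therefore $\Lambda=t+o(1)$.

For $s\in S$, \eqref{eq:overlap} gives $U_s=O(d/R+q^{-2})=o(1)$. So $\psi_s=o(1)$ by Lemma~\ref{lem:factors}(a). This contradicts~\eqref{eq:unsafe}, because $\re t>\kappa/4$. \hfill$\Diamond$

\emph{Claim 3:} For a sufficiently small absolute constant $\delta\in(0,1/4]$, the following holds. If $w\in W$, $s\in S$, and $w_i\geq1-\delta$ for all $i\in I_s$, then $\rho(\varphi_w)>\kappa/2$.

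\emph{Proof of Claim 3:} We evaluate at $t=\kappa/2$, so $x:=w+\sigma t\one$ is real and $\sigma\eta\leq x_i\leq w_i+\sigma$. We have
\[
|x_i-1|\leq\delta+\sigma\quad\text{for all}\quad i\in I_s\,,\qquad\frac1R\sum_{i\notin I_s}x_i\leq\delta+q\sigma\,.
\]
By Lemma~\ref{lem:ua} and~\eqref{eq:overlap}, both $U_s$ and $U$ equal $u(1)+O(\delta)+o(1)$, while $U_{s'}=O(\delta)+o(1)$ for $s'\neq s$. By concavity of the fourth root, for every $p\in\mathcal P$,
\[
\sum_{i\in I^p}a(x_i)\leq p^{3/4}\Big(4\sum_{i\in I^p}x_i\Big)^{1/4}\leq2q^{3/4}\,.
\]
Hence $\beta^{16}A\leq2q^{-1/20}=o(1)$. For small $\delta$ we also have $A_s\geq U_s/4\geq1/8$, so $\beta/A_s=o(1)$. Consequently,
\[
\Lambda=\frac\kappa2+O(\delta)+o(1)\,,\qquad\psi_s=\kappa+O(\delta)+o(1)\,,\qquad\psi_{s'}=O(\delta)+o(1)\quad\text{for all}\quad s'\neq s\,.
\]
Fix $\delta$ so small that, for large $q$, each of these errors is below $\kappa/8$. Then the point is safe, and exactly one factor of $\Pi(1/\Lambda)$ is negative. Since $Q\Lambda^J>0$, Lemma~\ref{lem:polynomial} gives $\varphi_w(\kappa/2)<0$. The leading coefficient of $\varphi_w$ is positive, so $\varphi_w$ has a real root larger than $\kappa/2$. \hfill$\Diamond$

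By Claim 1, Lemma~\ref{lem:smoothing} applies to $F$ and gives a hyperbolic polynomial $h$ of degree $D$ on $\R^{M+2}$. Define
\[
\mathcal K:=\left\{(\lambda,w)\in\R\times\R^I\,:\,\left(\lambda,\;\lambda\Big(\theta_0+\frac\kappa2\Big),\;w+\lambda\frac{\sigma\kappa}2\one\right)\in\mathcal C(h)\right\}\,.
\]
For $w\in W$ and $y:=(\theta_0,w)+(\kappa/2)e$, we have $\rho(F_y)=\rho(\varphi_w)-\kappa/2$. Moreover, $2\eta\sqrt D\leq3/q\leq\kappa/4$. Thus Claim 2 gives (i), and Claim 3 gives (ii).
\end{proof}

\section{Hyperbolicity Cones and Extension Complexity}\label{sec:extension}

Theorem~\ref{thm:separation} only excludes points that are close to a single forbidden codeword. A point that violates a facet of a polytope may instead be a mixture of many points. We bridge this gap by splitting the mixture into residue classes. If few points are close to violating the facet, then some prime puts them all into different classes. Within one class, a violation forces almost all the weight onto a single forbidden point, which Theorem~\ref{thm:separation} rules out. From now on, $\delta$ and $q_0$ are the constants of that theorem.

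\subsection{Compact Lifts}

Let $v_0,\dots,v_{N-1}$ be points of a Euclidean space, and let $X\subseteq\{0,\dots,N-1\}$. We call an affine function $f$ \emph{$m$-local} if
\begin{enumerate}[(1)]
\item $f(v_k)\geq0$ for all $k\in X$, and $\min_{0\leq k<N}f(v_k)=-1$;
\item $f(v_k)<1/\delta-1$ for at most $m$ indices $k$.
\end{enumerate}

\begin{thm}\label{thm:lift}
Let $d,m,r$ be positive integers with $N\leq2^d$, and let $q:=\max\{q_0,(dm)^{100}\}$. Suppose that for every residue class modulo a positive integer at most $q^2$, the convex hull of the points $v_k$ with $k$ in that class is empty or has a lift over $\R_+^r$. Then there is a convex set $Z$ such that
\[
\conv\{v_k:k\in X\}\subseteq Z\subseteq\conv\{v_0,\dots,v_{N-1}\}\,,\qquad\hxc(Z)\leq4rq^{20}\,,
\]
and every $m$-local function is nonnegative on $Z$.
\end{thm}

\begin{proof}
Let $\mathcal K$ and $h$ be given by Theorem~\ref{thm:separation} for $S:=\{0,\dots,2^d-1\}\setminus X$. For $i,j\in I$, let
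\[
V_{ij}:=\cone\{(1,v_k)\,:\,0\leq k<N\,,\ k\in i\cap j\}\,,
\]
where the cone over the empty set is $\{0\}$. We use the disjunctive construction of Balas~\cite{Balas}. Let $Z$ be the set of all $z$ for which the following system is solvable:
\begin{align}
&(w^i_j,\,y^i_j)\in V_{ij}&&\text{for all}\quad i,j\in I\,,\label{eq:sys1}\\
&\sum_{j\in I^{p'}}(w^i_j,\,y^i_j)=(\lambda^i,\,y^i)&&\text{for all}\quad i\in I\,,\ p'\in\mathcal P\,,\label{eq:sys2}\\
&\sum_{i\in I^p}(\lambda^i,\,y^i)=(1,\,z)&&\text{for all}\quad p\in\mathcal P\,,\label{eq:sys3}\\
&(\lambda^i,\,w^i)\in\mathcal K&&\text{for all}\quad i\in I\,.\label{eq:sys4}
\end{align}
Here $\lambda^i$ and $w^i_j$ are scalars, and $w^i:=(w^i_j)_{j\in I}$.

The set $i\cap j$ is empty or is a residue class modulo an integer at most $q^2$. Homogenizing the assumed lift of the corresponding polytope shows that $V_{ij}$ is a linear image of a linear section of $\R^{r+1}_+$. So $Z$ has a lift over $\R_+^{(r+1)M^2}\times\mathcal C(h)^M$. A product of hyperbolicity cones is the hyperbolicity cone of the product of their polynomials. Its dimension and degree are here at most $(r+1)q^4+2q^{20}\leq4rq^{20}$.

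For $k\in X$, the point $z=v_k$ is feasible with
\[
(\lambda^i,y^i):=\chi_k(i)\,(1,v_k)\,,\qquad(w^i_j,y^i_j):=\chi_k(i)\chi_k(j)\,(1,v_k)\,.
\]
Indeed, \eqref{eq:sys4} holds by Theorem~\ref{thm:separation}(i) and because $0\in\mathcal K$. Conditions \eqref{eq:sys1}--\eqref{eq:sys3} show that $Z$ lies in the convex hull of all the $v_k$.

Now let $f$ be $m$-local, and suppose that $f(z)<0$ for some $z\in Z$. Put $\mathcal N:=\{k:f(v_k)<1/\delta-1\}$. By~\eqref{eq:overlap}, at most $dm^2$ primes of $\mathcal P$ divide a difference of two distinct elements of $\mathcal N$. Since $R>dm^2$, there is $p\in\mathcal P$ such that each class in $I^p$ contains at most one element of $\mathcal N$.

If $\lambda^i=0$, then $y^i=0$. So by~\eqref{eq:sys3}, there is $i\in I^p$ with $\lambda^i>0$ and $f(y^i/\lambda^i)<0$. For every $p'\in\mathcal P$, conditions \eqref{eq:sys1} and~\eqref{eq:sys2} give a probability distribution $\mu$ on $i\cap\{0,\dots,N-1\}$ with
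\[
\frac{y^i}{\lambda^i}=\sum_k\mu_kv_k\qquad\text{and}\qquad\frac{w^i_j}{\lambda^i}=\sum_{k\in j}\mu_k\qquad\text{for all}\quad j\in I^{p'}\,.
\]
Some $s\in i$ has $f(v_s)<0$. This $s$ belongs to $S$. It is also the only element of $\mathcal N$ in the class $i$, so it does not depend on $p'$. We have
\[
0>f(y^i/\lambda^i)\geq-\mu_s+(1-\mu_s)\Big(\frac1\delta-1\Big)=\frac{1-\mu_s}\delta-1\,,
\]
and hence $\mu_s>1-\delta$. This holds for every $p'$. Therefore $w^i/\lambda^i$ lies in $W$, and all its entries on $I_s$ exceed $1-\delta$. By Theorem~\ref{thm:separation}(ii), this contradicts~\eqref{eq:sys4}.
\end{proof}

\subsection{Relationship to Polytopes}

We first apply Theorem~\ref{thm:lift} to the vertices of the cube.

\begin{proof}[Proof of Theorem~\ref{thm:relaxation}]
Let $N:=2^d$, let $v_k\in\{0,1\}^d$ be the vector of binary digits of $k$, and identify $X$ with a set of indices. Consider a residue class modulo an integer at most $q^2$. Its elements correspond to source--sink paths in a layered graph that reads the digits one at a time and records the current residue. This graph has at most $2dq^2$ arcs. Its polytope of unit flows is the convex hull of these paths, and it projects onto the convex hull of the corresponding $v_k$. So the hypothesis of Theorem~\ref{thm:lift} holds with $r:=2dq^2$.

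Let $f\geq0$ be valid for $X$ and violated by at least one and at most $m$ points of $\{0,1\}^d$. Scale $f$ so that its minimum over the cube is $-1$, attained at a vertex $v$. Identify each vertex of the cube with the set $Y\subseteq\{1,\dots,d\}$ of coordinates in which it differs from $v$. Then $f=\alpha(Y)-1$, where $\alpha(Y)=\sum_{l\in Y}\alpha_l$ and all $\alpha_l\geq0$. Call $Y$ \emph{light} if $\alpha(Y)<1$. There are at most $m$ light sets, and the empty set is one of them.

Suppose that $\alpha(Y)<1/\delta$. Partition $Y$ into as few parts as possible, each of them light or a singleton. Any two parts have total weight at least $1$, since otherwise they could be merged. So there are at most $\lceil2/\delta\rceil$ parts. It follows that there are at most
\[
m':=(d+m)^{\lceil2/\delta\rceil}
\]
such sets $Y$. That is, $f$ is $m'$-local.

Theorem~\ref{thm:lift}, applied with $m'$ in place of $m$, gives a set $Z$ on which all these functions $f$ are nonnegative. Inequalities that no vertex of the cube violates hold on $Z\subseteq[0,1]^d$ as well. The size of the lift is at most $8dq^{22}=(d+m)^{O(1)}$.
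\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $d\geq2$, open half-spaces cut out at most $2^{d^2}$ different subsets of $\{0,1\}^d$, see~\cite{Muroga}. Let $m:=d^2+d$, and let $X$ be uniformly random. A fixed set of more than $m$ points is disjoint from $X$ with probability less than $2^{-m}$. So with probability at least $1-2^{-d}$, every inequality valid for $X$ is violated by at most $m$ points of $\{0,1\}^d$. In that case the set $Z$ of Theorem~\ref{thm:relaxation} equals $\conv X$, and $(d+m)^c\leq d^{3c}$.
\end{proof}

Theorem~\ref{thm:relaxation} also covers entire classes of polytopes. The \emph{notch} of a nonempty set $X\subseteq\{0,1\}^d$ is the least $\nu$ such that $X$ meets every $\nu$-dimensional face of the cube~\cite{BFHW}. A matroid of rank $r$ is \emph{sparse paving} if the family $\mathcal H$ of its $r$-element nonbases satisfies $|H\cap H'|\leq r-2$ for all distinct $H,H'\in\mathcal H$.

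\begin{cor}\label{cor:classes}
Let $d\geq3$.
\begin{enumerate}[(i)]
\item If $X\subseteq\{0,1\}^d$ has notch at most $\nu\geq1$, then $\hxc(\conv X)\leq d^{O(\nu)}$.
\item The base polytope of every sparse paving matroid on $d$ elements has hyperbolic extension complexity $d^{O(1)}$.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), use the notation of the proof of Theorem~\ref{thm:relaxation}. The subsets of a light set $Y$ form a face of dimension $|Y|$ that is disjoint from $X$. So $|Y|<\nu$, and we may take $m=(d+1)^\nu$.

For (ii), the rank of a set $Y$ is $r-1$ if $Y\in\mathcal H$, and $\min\{|Y|,r\}$ otherwise. By Edmonds' theorem~\cite{Edmonds}, the base polytope is
\[
\Big\{x\in[0,1]^d\,:\,\sum_{l}x_l=r\,,\quad\sum_{l\in H}x_l\leq r-1\quad\text{for all}\quad H\in\mathcal H\Big\}\,.
\]
Let $X$ consist of the vertices of the cube at Hamming distance at least $2$ from every member of $\mathcal H$. A vertex outside $X$ has coordinate sum $r-1$, $r$ or $r+1$. Every three-dimensional face has four different coordinate sums, so $X$ has notch at most $3$.

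The set $X$ contains all bases. For $H\in\mathcal H$, it satisfies $\sum_{l\in H}(1-x_l)+\sum_{l\notin H}x_l\geq2$. On the hyperplane $\sum_lx_l=r$, this inequality reads $\sum_{l\in H}x_l\leq r-1$. Hence the base polytope is the intersection of $\conv X$ with this hyperplane, and (i) applies.
\end{proof}

Counting is also applied to subsets of the moment curve in~\cite{FRT,BDP,BPT}. In the plane, these polytopes typically have small hyperbolic lifts too.

\begin{cor}\label{cor:polygons}
For large $N$, all but a $1/N$ fraction of the sets $X\subseteq\{0,\dots,N-1\}$ have the property that $P_X:=\conv\{(k,k^2):k\in X\}$ satisfies $\hxc(P_X)\leq(\log N)^{O(1)}$.
\end{cor}

\begin{proof}
Let $v_k:=(k,k^2)$ and $d:=\lceil\log_2N\rceil$. The points in a residue class form an affine image of $\{(j,j^2):1\leq j\leq N'\}$ for some $N'\leq N$. By~\cite[Lemma 2]{BFMP}, their convex hull has a lift over $\R^r_+$ with $r=O(\log N)$.

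Let $g:=\lceil2\log_2N\rceil$. With probability at least $1-1/N$, a uniformly random $X$ meets every set of $g$ consecutive integers in $\{0,\dots,N-1\}$. Assume that it does. The edges of $P_X$ are given by affine functions $f$ of two kinds.

For the first kind, $f(v_k)=(k-a)(k-b)$, where $a<b$ are consecutive elements of $X$. Then $b-a\leq g$ and $f(v_k)\geq-g^2$ for all $k$. Only $O(g)$ indices satisfy $f(v_k)<g^2/\delta$.

For the second kind, $f(v_k)=(k-a)(b-k)$, where $a=\min X<g$ and $b=\max X\geq N-g$. Then $f(v_k)\geq-gN$ for all $k$, and $f(v_k)\geq(N/4)\min\{k-a,b-k\}$ for $a\leq k\leq b$. Only $O(g)$ indices satisfy $f(v_k)<gN/\delta$.

So each of these functions is nonnegative at all the $v_k$, or has a positive multiple that is $O(g)$-local. Theorem~\ref{thm:lift} with $m=O(g)$ gives $Z=P_X$ and the stated bound.
\end{proof}

\subsection{Relationship to Counting Bounds}

Both corollaries give exponential separations from semidefinite lifts. To see this, we use~\cite[Theorem 1]{AKW}. Let $\mathcal F$ be a finite family of at least two polytopes of positive dimension. Suppose that they lie in the ball of radius $\varrho$ around the origin of $\R^d$ and have pairwise Hausdorff distance at least $\Delta$. Then
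\[
\max_{P\in\mathcal F}\sxc(P)^4\geq\frac{\log_2|\mathcal F|}{8d\,\big(1+\log_2(2\varrho/\Delta)+\log_2\log_2|\mathcal F|\big)}\,.
\]

For $0/1$-polytopes one can take $\varrho=\sqrt d$ and $\Delta=1/\sqrt d$, see~\cite{AKW}. Graham and Sloane~\cite{GS} constructed a family of at least $\binom d{\lfloor d/2\rfloor}/d$ sets of size $\lfloor d/2\rfloor$ with pairwise Hamming distance at least $4$. Each of its subfamilies defines a sparse paving matroid. So some of the base polytopes in Corollary~\ref{cor:classes} have semidefinite extension complexity at least $2^{d/4-o(d)}$.

For the polygons $P_X$ one can take $\varrho=N^2$ and $\Delta=1/(3N)$, again as in~\cite{AKW}. Applying the bound to any $2^{N/2}$ or more of them shows that almost all satisfy $\sxc(P_X)=\Omega((N/\log N)^{1/4})$.

Finally, we explain how Theorem~\ref{thm:main} fits with the lower bounds of~\cite{BPT}, which concern one cone at a time. For a single hyperbolicity cone, such a bound remains true even without normalization. The argument is the usual one by quantifier elimination, compare~\cite{GPT,Saunderson}.

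\begin{prop}\label{prop:single}
For a fixed hyperbolicity cone $\mathcal C$ of size $n$, the number of $0/1$-polytopes in $\R^d$ that have a lift over $\mathcal C$ is at most $2^{(d+n)^{O(1)}}$.
\end{prop}

\begin{proof}
Let $\mathcal C=\mathcal C(h)$ with $h(e)>0$. A point $y$ lies in $\mathcal C$ exactly when all coefficients of $t\mapsto h(y+te)$ are nonnegative. A lift is specified by $O(n^2+dn)$ real parameters. The statement $x\in\pi(\mathcal C\cap L)$ is an existential formula with at most $n$ quantified variables and $O(d+n)$ polynomials of degree $O(n)$.

By quantifier elimination~\cite{Renegar}, its truth is determined by the signs of $2^{(d+n)^{O(1)}}$ polynomials of degree $2^{(d+n)^{O(1)}}$ in $x$ and the parameters. Substitute each of the $2^d$ points $x\in\{0,1\}^d$. The signs of the resulting polynomials in the parameters determine the vertex set of the polytope. For $s,\Delta\geq2$, any $s$ polynomials of degree at most $\Delta$ in $\ell$ variables have at most $(s\Delta)^{O(\ell)}$ sign patterns~\cite{PR}. This gives the bound.
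\end{proof}

So the lifts in Theorem~\ref{thm:main} necessarily use doubly exponentially many different cones. For linear and semidefinite lifts there is one cone of each size, and a bound for one cone is a bound for the whole class. Hyperbolicity cones of polynomial size are numerous enough to provide a suitable cone for almost every $0/1$-polytope.

\end{document}
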